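\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{mathptmx}
\usepackage{enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{knownthm}[thm]{Theorem}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\N{\mathbb N}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\B{\mathcal B}
\def\E{\mathcal E}
\def\Cor{\mathcal C}
\newcommand{\Folner}{F\o lner}

\begin{document}
\title[Multiple correlations of commuting actions]{Multiple correlations of commuting actions of amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Bergelson's convergence question for commuting actions of an amenable group has a negative answer for three or more actions. There is a locally finite metabelian group $G$ of exponent four with the following property: for every \Folner{} sequence $(F_n)$, there are commuting weakly mixing actions $T,S,R$ and a set $A$ such that
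$$
\frac1{|F_n|}\sum_{g\in F_n}\mu(T_gA\cap S_gA\cap R_gA)
$$
diverges. Thus no choice of \Folner{} sequence extends Tao's norm convergence theorem to this group. In fact, every bounded function on an infinite abelian quotient of $G$ is a correlation of three commuting actions. For each prime $p$ we obtain the same universality with $2p-1$ actions of a metabelian $p$-group. It follows that the multiple ergodic theorem holds throughout a solvable variety of prime-power exponent if and only if the variety is nilpotent. In the positive direction, we prove that the averages of $\mu(A_0\cap T_gA_1\cap S_gA_2\cap T_gS_gA_3)$ converge along two-sided \Folner{} sequences, for any two commuting actions of any countable amenable group. Hence all correlations formed from products of $k$ commuting actions have convergent averages precisely when $k\leq2$.
\end{abstract}

\maketitle

\section{Introduction}

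The multidimensional Szemer\'edi theorem of Furstenberg and Katznelson~\cite{FK} concerns the correlations of several commuting measure-preserving transformations. The associated averages converge in $L^2$. This was shown by Conze and Lesigne~\cite{CL} for two transformations and by Tao~\cite{Tao} for any number, and Walsh~\cite{Walsh} replaced commutativity by nilpotence. We study what happens when the transformations are replaced by commuting actions $T^1,\ldots,T^k$ of a countable amenable group $G$ on a probability space $(X,\B,\mu)$. With $U^i_gf=f\circ T^i_{g^{-1}}$ and a \Folner{} sequence $(F_n)$, the averages in Tao's theorem become
\begin{equation}\label{eq:separate}
\frac1{|F_n|}\sum_{g\in F_n}U^1_gf_1\cdot U^2_gf_2\cdots U^k_gf_k,
\qquad f_i\in L^\infty(X,\mu).
\end{equation}

The existing theory for general amenable groups mostly treats a different, triangular configuration, in which $f_i$ is moved by $T_g^1\cdots T_g^i$. Its norm convergence is due to Bergelson, McCutcheon and Zhang~\cite{BMZ} for $k=2$ and to Zorin-Kranich~\cite{ZK} for all $k$. Austin~\cite{Austin} gave another proof, together with multiple recurrence. For abelian $G$ the two configurations are equivalent, because the quotient of two commuting actions is again an action. For nilpotent $G$, the averages \eqref{eq:separate} are covered by the polynomial theorem in~\cite{ZK}. In general, their convergence requires a positive answer to the following scalar question, which Bergelson asked for $k=2$.

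\begin{ques}[cf.\ Bergelson {\cite[Question~13]{Bergelson}}]\label{ques:main}
Given $k$ commuting measure-preserving actions of a countable amenable group, a measurable set $A$ and a \Folner{} sequence $(F_n)$, must the averages
$$
\frac1{|F_n|}\sum_{g\in F_n}\mu(T^1_gA\cap\cdots\cap T^k_gA)
$$
converge?
\end{ques}

Luo recently settled the case $k=2$ by operator-algebraic methods.

\begin{knownthm}[Luo {\cite[Theorem~1.1]{Luo}}]\label{thm:luo}
If $U,U'$ are commuting unitary representations of a countable amenable group, then $|F_n|^{-1}\sum_{g\in F_n}U_g^*U'_g$ converges in the weak operator topology for each left or right \Folner{} sequence $(F_n)$.
\end{knownthm}

We show that the answer is negative for every $k\geq3$. Moreover, it cannot be repaired by choosing the \Folner{} sequence, or by assuming that the actions are weakly mixing. For a prime $p$, let $V_p$ be the direct sum of countably many cyclic groups of order $p$, written multiplicatively. In Section~\ref{sec:identity} we define a countable, locally finite, metabelian group $G_p$ of exponent $p^2$ and a surjective homomorphism $g\mapsto\bar g$ from $G_p$ to $V_p$.

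\begin{thm}\label{thm:main}
For every set $P\subseteq V_2$ containing the identity, there are three commuting weakly mixing actions $T,S,R$ of $G_2$ on a standard probability space and a set $A$ with $\mu(A)=1/4$ such that, for all $g\ne e$,
$$
\mu(T_gA\cap S_gA\cap R_gA)=
\begin{cases}
1/32,&\bar g\in P,\\
0,&\bar g\notin P.
\end{cases}
$$
Given any left or right \Folner{} sequence in $G_2$, one can choose $P$ so that the averages of these numbers have lower limit $0$ and upper limit $1/32$.
\end{thm}

In particular, $G_2$ has no \Folner{} sequence along which the averages \eqref{eq:separate} always converge, even weakly. For $P=\{1\}$, the triple return set is a normal subgroup of infinite index, so it also has density zero along all \Folner{} sequences.

Theorem~\ref{thm:main} is an instance of a universality phenomenon, which is not restricted to the prime two.

\begin{thm}\label{thm:universal}
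Let $p$ be a prime and $k=2p-1$. For every bounded function $\psi:V_p\to\C$, there are $k$ commuting weakly mixing actions of $G_p$ and functions $f_1,\ldots,f_k\in L^\infty(X,\mu)$ such that
$$
\int_X U^1_gf_1\cdots U^k_gf_k\,d\mu=\psi(\bar g)
\qquad(g\in G_p).
$$
If the values of $\psi$ are $p$th roots of unity, one can arrange that $|f_i|=1$ and that the integrand equals $\psi(\bar g)$ at every point.
\end{thm}

Several divergence results for noncommutative averages are known. Bergelson and Leibman~\cite{BL} constructed them for two elements of a solvable group of exponential growth. Frantzikinakis, Lesigne and Wierdl~\cite{FLW} showed that two transformations with no commutation relation can have an arbitrarily prescribed set of joint return times. Bergelson and Rodr\'iguez-Mart\'in~\cite{BRM} showed that the averages of $\mu(A\cap T_{g^r}A)$, $r\geq3$, can diverge along a two-sided \Folner{} sequence. These examples involve noncommuting transformations or powers of the parameter. In ours, the actions commute and each is evaluated at $g$ itself.

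We can also say which products of the actions cause divergence. For $E\subseteq[k]=\{1,\ldots,k\}$, put $U^E_g=\prod_{i\in E}U^i_g$. If $\E$ is a nonempty family of subsets of $[k]$, an \emph{$\E$-correlation} on $G$ is a function
\begin{equation}\label{eq:correlation}
\Psi(g)=\int_X\prod_{E\in\E}U^E_gf_E\,d\mu,
\qquad f_E\in L^\infty(X,\mu),
\end{equation}
arising from some $k$ commuting actions of $G$. Triangular configurations correspond to families totally ordered by inclusion. We say that $\E$ \emph{separates} a set $I\subseteq[k]$ if, for each ordered pair of distinct $i,j\in I$, some member of $\E$ contains $i$ and omits $j$.

\begin{thm}\label{thm:patterns}
Let $\E$ be a nonempty family of subsets of $[k]$.
\begin{enumerate}[\rm(a)]
\item Suppose that at most one pair of members of $\E$ is incomparable under inclusion. Then, on every countable amenable group, the averages of each $\E$-correlation converge to a common limit along all two-sided \Folner{} sequences.
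\item Suppose that $\E$ separates a set of three indices. Then $g\mapsto\psi(\bar g)$ is an $\E$-correlation on $G_2$ for every bounded $\psi:V_2\to\C$. Along each left or right \Folner{} sequence in $G_2$, some $\E$-correlation has divergent averages.
\end{enumerate}
Consequently, the conclusion of {\rm(a)} holds for the family of all subsets of $[k]$ if and only if $k\leq2$.
\end{thm}

For $k=2$, part~(a) gives convergence for the square configuration
$$
\mu(A_0\cap T_gA_1\cap S_gA_2\cap T_gS_gA_3).
$$
Part~(b) applies, for example, to $\{1\},\{1,2\},\{3\},\{2,3\}$, which is the union of two triangular configurations.

Finally, the groups $G_p$ are the only obstruction in a natural class. Recall that a \emph{variety} is the class of all groups satisfying a given set of laws.

\begin{cor}\label{cor:variety}
For a solvable variety $\mathfrak V$ whose exponent is a power of a prime $p$, the following are equivalent.
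\begin{enumerate}[\rm(i)]
\item The variety $\mathfrak V$ is nilpotent.
\item For every countable $G\in\mathfrak V$ and every $k$, the averages \eqref{eq:separate} always converge in $L^2$ along two-sided \Folner{} sequences.
\item Every countable $G\in\mathfrak V$ has a \Folner{} sequence along which the integrals of the averages \eqref{eq:separate}, with $k=2p-1$, always converge.
\end{enumerate}
\end{cor}

Our groups are not finitely generated, and we do not decide Question~\ref{ques:main} for finitely generated groups. The two parts of Theorem~\ref{thm:patterns} do not cover every family; $\{\{1\},\{1,2\},\{3\}\}$ is one that remains. Part~(a) concerns correlations and does not assert norm convergence. The positivity problem for square averages in \cite{BRM,Luo} is not settled here.

The negative results come from one identity in the group algebra $\F_p[V_p]$. We construct maps $\Phi_1,\ldots,\Phi_{2p-1}$ on $G_p^{2p-1}$ satisfying
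$$
\sum_i\Phi_i(x_1,\ldots,x_ig,\ldots,x_{2p-1})=\bar g
$$
for all $x$ and $g$. Since the elements of $V_p$ are linearly independent in the group algebra, a linear functional turns the right side into an arbitrary function of $\bar g$. The description of $G_p$ is Magnus's embedding~\cite{Magnus}. The binomial congruences we use are familiar from proofs of the Erd\H{o}s--Ginzburg--Ziv theorem; see~\cite{AD}. The actions are shifts on spaces of solutions of linear equations, in the manner of Ledrappier~\cite{Ledrappier}. For the positive result, we start from Theorem~\ref{thm:luo} and adjoin smallest and largest members one at a time, using the differencing step of the van der Corput method as in~\cite{BMZ,Austin}.

Section~\ref{sec:prelim} collects general facts on correlations, and Section~\ref{sec:nested} proves convergence. The identity is established in Section~\ref{sec:identity} and applied in Section~\ref{sec:universal}. Section~\ref{sec:examples} gives torsion-free and FC examples.

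\section{Preliminaries}\label{sec:prelim}

All acting groups are countable, and all actions are measure-preserving left actions on probability spaces. Actions $T,S$ commute if $T_gS_h=S_hT_g$ for all $g,h$. Thus $k$ commuting actions of $G$ are the same thing as an action of $G^k$. For $E\subseteq[k]$, let $g^E\in G^k$ have entry $g$ in the coordinates belonging to $E$ and entry $e$ elsewhere. An action $T$ is weakly mixing if $T\times T$ is ergodic.

Nonempty finite sets $F_n$ form a left \Folner{} sequence if $|hF_n\triangle F_n|=o(|F_n|)$ for every $h$, and a right \Folner{} sequence if $|F_nh\triangle F_n|=o(|F_n|)$ for every $h$. A sequence with both properties is two-sided.

\begin{lem}\label{lem:oscillation}
Let $\pi:G\to V$ be a homomorphism onto an infinite group, and let $(F_n)$ be a left or right \Folner{} sequence in $G$. There is $P\subseteq V$ containing the identity such that
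$$
\liminf_n\frac{|F_n\cap\pi^{-1}P|}{|F_n|}=0,
\qquad
\limsup_n\frac{|F_n\cap\pi^{-1}P|}{|F_n|}=1.
$$
\end{lem}

\begin{proof}
Any two fibers of $\pi$ are both left and right translates of each other. The sizes of their intersections with $F_n$ therefore differ by $o(|F_n|)$. As there are infinitely many fibers, each has density zero along $(F_n)$.

Put $W_0=\{1\}$. Given the finite set $W_{j-1}$, choose $n_j>n_{j-1}$ with
$$
|F_{n_j}\cap\pi^{-1}W_{j-1}|\leq|F_{n_j}|/j,
$$
and put $W_j=W_{j-1}\cup\pi(F_{n_j})$. Let $P$ be the union of $W_0$ and the sets $W_j\setminus W_{j-1}$ with $j$ even. The proportion of $F_{n_j}$ lying in $\pi^{-1}P$ is at least $1-1/j$ for even $j$ and at most $1/j$ for odd $j$.
\end{proof}

Write $\Cor_G(\E)$ for the set of functions \eqref{eq:correlation} in which $\|f_E\|_\infty\leq1$ for all $E$. The probability space and the actions are allowed to vary.

\begin{lem}\label{lem:closed}
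The set $\Cor_G(\E)$ is convex. It is closed under pointwise limits and under multiplication by scalars of modulus at most one.
\end{lem}

\begin{proof}
Let $\mathbb D$ be the closed unit disc, and let $Y$ be the compact metrizable space of families $\omega=(\omega_E)_{E\in\E}$ of functions $G^k\to\mathbb D$. The group $G^k$ acts on $Y$ by the shift
\begin{equation}\label{eq:shift}
(T_y\omega)_E(x)=\omega_E(y^{-1}x).
\end{equation}
For an invariant probability measure $\nu$ on $Y$, the functions $\omega\mapsto\omega_E(e)$ have the correlation
$$
\Psi_\nu(g)=\int_Y\prod_{E\in\E}\omega_E(g^E)\,d\nu(\omega).
$$
Conversely, given an action of $G^k$ on $X$ and functions $f_E:X\to\mathbb D$, send $z\in X$ to the point $\omega$ with $\omega_E(x)=f_E(T_{x^{-1}}z)$. This map is equivariant, and the image $\nu$ of $\mu$ satisfies $\Psi_\nu=\Psi$. Hence $\Cor_G(\E)$ is the image of the compact convex set of invariant probability measures on $Y$ under the affine map $\nu\mapsto\Psi_\nu$. This map is continuous for pointwise convergence. Scalars can be absorbed into one of the $f_E$.
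\end{proof}

The next lemma converts a functional equation into a correlation.

\begin{lem}\label{lem:realization}
Let $p$ be a prime, $\zeta=\exp(2\pi i/p)$ and $c:G\to\F_p$. Let $\Omega_c$ be the set of families $(\omega_E)_{E\in\E}$ of functions $G^k\to\F_p$ such that
\begin{equation}\label{eq:solution}
\sum_{E\in\E}\omega_E(xg^E)=c(g)
\qquad(x\in G^k,\ g\in G).
\end{equation}
If $\Omega_c$ is nonempty, it is a coset of the compact group $\Omega_0$, and the shift \eqref{eq:shift} preserves the translate $\mu_c$ of Haar measure to this coset. The functions $f_E(\omega)=\zeta^{\omega_E(e)}$ satisfy
$$
\prod_{E\in\E}U^E_gf_E=\zeta^{c(g)}
\quad\text{everywhere on }\Omega_c.
$$
\end{lem}

\begin{proof}
The equations \eqref{eq:solution} are linear, and each involves finitely many coordinates. So $\Omega_0$ is a closed subgroup of $\F_p^{\E\times G^k}$ and $\Omega_c$ is one of its cosets. Replacing $x$ by $y^{-1}x$ shows that the group automorphism $T_y$ preserves $\Omega_0$ and $\Omega_c$. It therefore preserves the unique probability measure on $\Omega_c$ that is invariant under translations by $\Omega_0$. Finally, $U^E_gf_E(\omega)=\zeta^{\omega_E(g^E)}$, and we apply \eqref{eq:solution} with $x=e$.
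\end{proof}

An infinite abelian quotient allows us to impose weak mixing without changing the correlations in \eqref{eq:separate}.

\begin{lem}\label{lem:mixing}
Let $g\mapsto\bar g$ be a homomorphism of $G$ onto an infinite abelian group $V$, and let $T^1,\ldots,T^k$ be commuting actions on $(X,\mu)$. The formula
$$
(\widetilde T^i_g\xi)(v)=T^i_g\bigl(\xi(\bar g^{-1}v)\bigr)
$$
defines commuting weakly mixing actions on $(X^V,\mu^{\otimes V})$. For $\widetilde f(\xi)=f(\xi(1))$, we have
\begin{equation}\label{eq:mixing}
\widetilde U^i_g\widetilde f(\xi)=(U^i_gf)(\xi(\bar g)).
\end{equation}
\end{lem}

\begin{proof}
Each $\widetilde T^i$ is the product of a coordinatewise action and an action by permutations of coordinates, and these commute. The permutations also commute with one another, since $V$ is abelian. This gives commuting measure-preserving actions, and \eqref{eq:mixing} follows from the definition.

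A set $C\subseteq(X\times X)^V$ depending on finitely many coordinates is independent of its image under $\widetilde T^i_g\times\widetilde T^i_g$ whenever $\bar g$ lies outside a finite set. Approximating an invariant set by such sets shows that its measure equals its own square. Thus $\widetilde T^i\times\widetilde T^i$ is ergodic.
\end{proof}

\section{Nested configurations}\label{sec:nested}

Fix a countable amenable group $G$. Call $\E$ \emph{convergent} if the averages of every $\E$-correlation on $G$ converge along every two-sided \Folner{} sequence. The limit is then independent of the sequence, because two such sequences can be interleaved.

\begin{lem}\label{lem:base}
If $\E$ is convergent, then so is $\E\cup\{\varnothing\}$.
\end{lem}

\begin{proof}
We may assume that $\varnothing\notin\E$. Take functions with $\|f_E\|_\infty\leq1$ and a two-sided \Folner{} sequence, and put
$$
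a_g=\prod_{E\in\E}U^E_gf_E,\qquad
A_n=\frac1{|F_n|}\sum_{g\in F_n}a_g.
$$
It suffices to prove that $(A_n)$ converges weakly in $L^2(X,\mu)$.

Let $w$ be the weak limit of a subsequence $(A_{n_j})$. For fixed $g$, the left \Folner{} property allows us to replace $F_{n_j}$ by $gF_{n_j}$. Hence
\begin{equation}\label{eq:difference}
\begin{aligned}
\langle a_g,w\rangle
&=\lim_j\frac1{|F_{n_j}|}\sum_{b\in F_{n_j}}\langle a_g,a_{gb}\rangle\\
&=\lim_j\frac1{|F_{n_j}|}\sum_{b\in F_{n_j}}
\int_X\prod_{E\in\E}U^E_g\bigl(f_E\,\overline{U^E_bf_E}\bigr)\,d\mu.
\end{aligned}
\end{equation}
For each $b$, the last integral belongs to $\Cor_G(\E)$ as a function of $g$. By Lemma~\ref{lem:closed}, so does $g\mapsto\langle a_g,w\rangle$. Since $\E$ is convergent, the full sequence $\langle A_n,w\rangle$ converges.

If $w'$ is another weak subsequential limit, it follows that $\langle w',w\rangle=\langle w,w\rangle$. By symmetry, $\langle w,w'\rangle=\langle w',w'\rangle$. These equalities give $\|w-w'\|^2=0$. A bounded sequence in a Hilbert space with only one weak subsequential limit converges weakly.
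\end{proof}

\begin{lem}\label{lem:extreme}
Suppose that $\E$ is convergent. If $C\subseteq[k]$ is contained in every member of $\E$, or contains every member of $\E$, then $\E\cup\{C\}$ is convergent.
\end{lem}

\begin{proof}
If all members of a family contain $C$, then applying $U^C_{g^{-1}}$ to the integrand gives
$$
\int_X\prod_EU^E_gf_E\,d\mu=\int_X\prod_EU^{E\setminus C}_gf_E\,d\mu.
$$
So removing $C$ from all members does not affect convergence. In the first case, we remove $C$, apply Lemma~\ref{lem:base}, and restore $C$.

Similarly, applying $U^{[k]}_{g^{-1}}$ gives
$$
\int_X\prod_EU^E_gf_E\,d\mu=\int_X\prod_EU^{[k]\setminus E}_{g^{-1}}f_E\,d\mu.
$$
Inversion preserves the class of two-sided \Folner{} sequences. Thus a family is convergent if and only if the family of complements is convergent. This reduces the second case to the first.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:patterns}(a)]
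A family with one member has constant correlations. A family $\{E,E'\}$ with two members has correlations
$$
\int_XU^E_gf\cdot U^{E'}_gf'\,d\mu
=\bigl\langle(U^{E\setminus E'}_g)^*U^{E'\setminus E}_gf',\overline f\bigr\rangle.
$$
The two representations on the right commute, because their index sets are disjoint. This family is therefore convergent by Theorem~\ref{thm:luo}.

If $\E$ is totally ordered, start with one member and apply Lemma~\ref{lem:extreme} repeatedly. Otherwise, let $E,E'$ be its incomparable pair. Every other member is comparable with both and cannot lie between them. It is thus contained in both or contains both. The other members are also comparable with one another. Starting from $\{E,E'\}$, adjoin the smaller members in decreasing order and the larger members in increasing order. Lemma~\ref{lem:extreme} applies at each step.
\end{proof}

\section{A metabelian identity}\label{sec:identity}

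Fix a prime $p$, and let $v_1,v_2,\ldots$ be the standard generators of $V_p$. Write
$$
\Lambda=\F_p[V_p],\qquad t_s=v_s-1.
$$
The ring $\Lambda$ is commutative and $t_s^p=0$. Let $M$ be the free $\Lambda$-module with basis $e_1,e_2,\ldots$, and let $\partial:M\to\Lambda$ be the module homomorphism with $\partial e_s=t_s$. Define
\begin{equation}\label{eq:group}
G_p=\{(a,u)\in M\times V_p:\partial a=u-1\},\qquad
(a,u)(m,h)=(ha+m,uh).
\end{equation}
This is a subgroup of the semidirect product of $M$ and $V_p$. Indeed,
$$
\partial(ha+m)=h(u-1)+h-1=uh-1,\qquad
\partial(-u^{-1}a)=u^{-1}-1.
$$
For $g=(m,h)$, put $\bar g=h$. This homomorphism is onto, since $(e_s,v_s)\in G_p$. Its kernel is isomorphic to the elementary abelian $p$-group $\ker\partial$. Hence $G_p$ is countable, metabelian and locally finite, and in particular amenable. Its exponent divides $p^2$, and $(e_1,v_1)$ has order $p^2$.

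Although we cannot divide by $p$, the product $\partial a_1\cdots\partial a_p$ can be shared symmetrically among its $p$ arguments.

\begin{lem}\label{lem:form}
There is a $\Lambda$-multilinear map $B:M^p\to\Lambda$, symmetric in its last $p-1$ arguments, such that
\begin{equation}\label{eq:form}
\sum_{i=1}^pB(a_i;a_1,\ldots,\widehat{a_i},\ldots,a_p)
=\partial a_1\cdots\partial a_p.
\end{equation}
\end{lem}

\begin{proof}
For indices $s_1,\ldots,s_p$, let $s$ be their minimum and $r$ the number of times it occurs. Define
$$
B(e_{s_1};e_{s_2},\ldots,e_{s_p})=
\begin{cases}
r^{-1}t_{s_1}\cdots t_{s_p},&s_1=s\text{ and }r<p,\\
0,&\text{otherwise},
\end{cases}
$$
and extend by multilinearity. The required symmetry is clear. It is enough to check \eqref{eq:form} on basis vectors. If $r<p$, the left side consists of $r$ copies of $r^{-1}t_{s_1}\cdots t_{s_p}$. If $r=p$, the left side is zero and the right side is $t_s^p=0$.
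\end{proof}

\begin{lem}\label{lem:binomial}
For elements $u_1,\ldots,u_{2p-1}$ of a commutative $\F_p$-algebra, write $u_K=\prod_{j\in K}u_j$. Then
$$
\sum_{|K|=p}\ \prod_{j\in K}(u_j-1)=\sum_{|K|=p}u_K-1,
$$
where $K$ ranges over subsets of $[2p-1]$.
\end{lem}

\begin{proof}
Expand the left side. For $|J|=j\leq p$, the coefficient of $u_J$ is
$$
(-1)^{p-j}\binom{2p-1-j}{p-1}.
$$
It equals $1$ when $j=p$. For $j<p$, Lucas's theorem gives
$\binom{2p-1-j}{p-1}\equiv\binom{p-1-j}{p-1}\pmod p$. The coefficient is therefore zero for $0<j<p$, and is $(-1)^p=-1$ in $\F_p$ for $j=0$.
\end{proof}

Put $k=2p-1$. For $x\in G_p^k$, write $x_j=(a_j,u_j)$. If $|J|=p-1$, let $B(a;a_J)$ denote the value of $B$ with first argument $a$ and remaining arguments $a_j$, $j\in J$. Define $\Phi_i:G_p^k\to\Lambda$ by
\begin{equation}\label{eq:Phi}
\Phi_i(x)=\sum_{\substack{|K|=p\\ \min K=i}}u_K
-\sum_{\substack{|J|=p-1\\ i\notin J}}B(a_i;a_J),
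\end{equation}
where $J,K\subseteq[k]$.

\begin{prop}\label{prop:identity}
For all $x\in G_p^{k}$ and $g\in G_p$,
\begin{equation}\label{eq:identity}
\sum_{i=1}^{k}\Phi_i(xg^{\{i\}})=\bar g\quad\text{in }\Lambda.
\end{equation}
\end{prop}

\begin{proof}
Write $g=(m,h)$. Passing from $x$ to $xg^{\{i\}}$ replaces $(a_i,u_i)$ by $(ha_i+m,u_ih)$ and fixes the other coordinates. Each $K$ in \eqref{eq:Phi} contains $i$, so
$$
\Phi_i(xg^{\{i\}})=h\Phi_i(x)-\sum_{\substack{|J|=p-1\\ i\notin J}}B(m;a_J).
$$
Each $J$ omits exactly $k-(p-1)=p$ indices. The terms containing $m$ therefore cancel when we sum over $i$, and it remains to show that $\sum_i\Phi_i(x)=1$.

Group the pairs $(i,J)$ according to $K=J\cup\{i\}$. By Lemma~\ref{lem:form} and the relations $\partial a_j=u_j-1$,
$$
\sum_i\sum_{J\not\ni i}B(a_i;a_J)
=\sum_{|K|=p}\sum_{i\in K}B(a_i;a_{K\setminus\{i\}})
=\sum_{|K|=p}\ \prod_{j\in K}(u_j-1).
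$$
The first sums in \eqref{eq:Phi} add up to $\sum_{|K|=p}u_K$. Lemma~\ref{lem:binomial} now gives $\sum_i\Phi_i(x)=1$.
\end{proof}

For $p=2$, each term in \eqref{eq:Phi} involves only two coordinates. This gives a more flexible version of the identity.

\begin{prop}\label{prop:separated}
Let $k\geq3$ be arbitrary, and suppose that a family $\E$ of subsets of $[k]$ separates three indices. There are maps $\Phi_E:G_2^k\to\F_2[V_2]$ such that
$$
\sum_{E\in\E}\Phi_E(xg^E)=\bar g
\qquad(x\in G_2^k,\ g\in G_2).
$$
\end{prop}

\begin{proof}
We may take the indices to be $1,2,3$. For distinct $i,j\leq3$, choose $E_{ij}\in\E$ containing $i$ and omitting $j$. Put
$$
\Phi_{ij}(x)=
\begin{cases}
B(a_i;a_j)+u_iu_j,&i<j,\\
B(a_i;a_j),&i>j.
\end{cases}
$$
For $g=(m,h)$, we have $\Phi_{ij}(xg^{E_{ij}})=h\Phi_{ij}(x)+B(m;a_j)$. In the sum over the six ordered pairs, each $B(m;a_j)$ occurs twice. By \eqref{eq:form}, that sum equals
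$$
h\sum_{i<j}\bigl((u_i+1)(u_j+1)+u_iu_j\bigr)
=h\sum_{i<j}(u_i+u_j+1)=h.
$$
Let $\Phi_E$ be the sum of the $\Phi_{ij}$ with $E_{ij}=E$.
\end{proof}

\section{Universal correlations}\label{sec:universal}

Every function $\beta:V_p\to\F_p$ extends uniquely to an $\F_p$-linear functional on $\Lambda$, which we also denote by $\beta$. Applying it to the identities of Section~\ref{sec:identity} produces solutions of \eqref{eq:solution} with $c(g)=\beta(\bar g)$.

\begin{lem}\label{lem:universal}
Suppose that maps $\Phi_E:G_p^k\to\Lambda$ satisfy $\sum_{E\in\E}\Phi_E(xg^E)=\bar g$ for all $x,g$. Then $g\mapsto\psi(\bar g)$ is an $\E$-correlation for every bounded $\psi:V_p\to\C$. If $\psi$ takes values in the $p$th roots of unity, the functions $f_E$ can be chosen unimodular, with $\prod_EU^E_gf_E=\psi(\bar g)$ everywhere.
\end{lem}

\begin{proof}
If $\psi=\zeta^\beta$, apply Lemma~\ref{lem:realization} to $c(g)=\beta(\bar g)$. The set $\Omega_c$ is nonempty, since it contains $(\beta\circ\Phi_E)_{E\in\E}$. This proves the second assertion.

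Regard functions on $V_p$ as functions on $G_p$. For $P\subseteq V_p$, Lemma~\ref{lem:closed} now gives
$$
\tfrac12(\zeta-1)1_P=\tfrac12\zeta^{1_P}+\tfrac12(-1)\in\Cor_{G_p}(\E).
$$
A function $\psi:V_p\to[0,1]$ is the uniform limit of the convex combinations $N^{-1}\sum_{j=1}^N1_{\{\psi\geq j/N\}}$. Hence $\frac12(\zeta-1)\psi\in\Cor_{G_p}(\E)$. By Lemma~\ref{lem:closed}, the scalar multiples of members of $\Cor_{G_p}(\E)$ form a vector space, and these multiples are exactly the $\E$-correlations. Every bounded function is a linear combination of four functions with values in $[0,1]$, so the first assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Proposition~\ref{prop:identity} and Lemma~\ref{lem:universal} give all the assertions except weak mixing. Apply Lemma~\ref{lem:mixing} with $V=V_p$. By \eqref{eq:mixing}, the new integrand is the old integrand evaluated at $\xi(\bar g)$. Both its integral and the pointwise identity are preserved.
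\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:patterns}(b)]
The first assertion follows from Proposition~\ref{prop:separated} and Lemma~\ref{lem:universal}. For the second, take $\psi=1_P$ with $P$ from Lemma~\ref{lem:oscillation}. The family of all subsets of $[k]$ has at most one incomparable pair when $k\leq2$ and separates $\{1,2,3\}$ when $k\geq3$. This proves the last statement of the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\beta:V_2\to\F_2$ vanish exactly on $P$, and put $c(g)=\beta(\bar g)$. By Proposition~\ref{prop:identity}, the space $\Omega_c$ of triples $\omega_i:G_2^3\to\F_2$ satisfying
\begin{equation}\label{eq:triple}
\omega_1(xg^{\{1\}})+\omega_2(xg^{\{2\}})+\omega_3(xg^{\{3\}})=c(g)
\end{equation}
is nonempty. Equip it with the measure $\mu_c$ and the three commuting actions $T^1,T^2,T^3$ from Lemma~\ref{lem:realization}. Set
$$
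A=\{\omega\in\Omega_c:\omega_1(e)=\omega_2(e)=\omega_3(e)=0\}.
$$

Fix $g\ne e$ and consider the matrix $N(\omega)$ with entries $N_{ij}=\omega_i(g^{\{j\}})$. The set $T^j_gA$ is defined by the vanishing of the $j$th column. Thus
$$
T^1_gA\cap T^2_gA\cap T^3_gA=\{\omega:N(\omega)=0\}.
$$
Since $c(e)=0$, equation \eqref{eq:triple} gives $\omega_1+\omega_2+\omega_3=0$ on $G_2^3$. So every column of $N$ has sum zero. Taking $x=e$ in \eqref{eq:triple} shows that the trace of $N$ is $c(g)$. Let $L$ be the space of $3\times3$ matrices over $\F_2$ with zero column sums and zero trace. These four conditions are independent, so $\dim L=5$.

We claim that $N(\Omega_0)=L$. The inclusion $N(\Omega_0)\subseteq L$ was just shown. For arbitrary functions $\eta_1,\eta_2,\eta_3:G_2\to\F_2$, the triple
$$
\omega_i(x)=\sum_{j\ne i}\eta_j(x_j)
$$
belongs to $\Omega_0$, because each $\eta_j(x_j)$ occurs twice on the left of \eqref{eq:triple}. Its matrix has diagonal entries $N_{ii}=\sum_{j\ne i}\eta_j(e)$. The values $\eta_j(e)$ can therefore be chosen to produce any diagonal of trace zero. Since $g\ne e$, we may then change $\eta_j(g)$ separately. This changes the two off-diagonal entries of column $j$ and no others. We obtain $4\cdot2^3=32$ different matrices, which proves the claim.

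The image of Haar measure on $\Omega_0$ is thus uniform on $L$. Consequently, $N$ is uniformly distributed under $\mu_c$ on the coset of $L$ consisting of matrices with zero column sums and trace $c(g)$. This coset contains zero exactly when $c(g)=0$. Therefore
$$
\mu_c(T^1_gA\cap T^2_gA\cap T^3_gA)=\tfrac1{32}1_P(\bar g).
$$
The same triples show that $(\omega_i(e))_{i\leq3}$ is uniform on the four vectors with sum zero. Hence $\mu_c(A)=1/4$.

Now apply Lemma~\ref{lem:mixing}, and replace $A$ by $\{\xi:\xi(1)\in A\}$. The resulting actions $T,S,R$ are weakly mixing, and by \eqref{eq:mixing} the two measures just computed are unchanged. Finally, given a \Folner{} sequence, choose $P$ by Lemma~\ref{lem:oscillation}. The single term $g=e$ does not affect the upper or lower limit, since $|F_n|\to\infty$.
\end{proof}

\begin{rem}
In the weakly mixing system, $A$ depends on the coordinate $\xi(1)$, while $T_gA$, $S_gA$ and $R_gA$ depend on $\xi(\bar g)$. Thus
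$$
\mu(A\cap T_gA\cap S_gA\cap R_gA)=\tfrac1{128}1_P(\bar g)
\qquad(\bar g\ne1),
$$
and the averages of Furstenberg--Katznelson type diverge as well.
\end{rem}

\begin{proof}[Proof of Corollary~\ref{cor:variety}]
Assume (i). The transformations $T^i_g$ generate a quotient of $G^k$, which is nilpotent. Zorin-Kranich~\cite[Theorem~1.1]{ZK} proved norm convergence of multiple ergodic averages along polynomial maps from an amenable group into a nilpotent group of measure-preserving transformations. Homomorphisms are polynomial maps, so (ii) holds. Every countable amenable group has a two-sided \Folner{} sequence, so (ii) implies (iii).

Suppose that $\mathfrak V$ is not nilpotent. Let $\mathfrak A_p\mathfrak A_p$ be the variety of extensions of one elementary abelian $p$-group by another. By the classification of solvable just-non-Cross varieties~\cite{KN,Olshanskii}, a solvable variety of $p$-power exponent either is generated by a finite group or contains $\mathfrak A_p\mathfrak A_p$. A finite $p$-group generates a nilpotent variety, so the second alternative holds and $G_p\in\mathfrak V$. Given any \Folner{} sequence in $G_p$, apply Theorem~\ref{thm:universal} to $\psi=1_P$, with $P$ from Lemma~\ref{lem:oscillation}. The averages of this correlation diverge, so (iii) fails.
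\end{proof}

\section{Examples}\label{sec:examples}

\begin{exam}
The free metabelian group $\Gamma$ of countably infinite rank is torsion-free. It has no \Folner{} sequence along which the answer to Question~\ref{ques:main} is positive for three weakly mixing actions.
\end{exam}

\begin{proof}
Since $G_2$ is countable and metabelian, it is a quotient of $\Gamma$. The actions in Theorem~\ref{thm:main} lift to commuting weakly mixing actions of $\Gamma$. Choose $P$ by applying Lemma~\ref{lem:oscillation} to the composition $\Gamma\to G_2\to V_2$.
\end{proof}

A group is FC if its conjugacy classes are finite. For such groups, the operators in Theorem~\ref{thm:luo} converge strongly along all one-sided \Folner{} sequences~\cite[Section~3]{Luo}. Triple correlations can nevertheless diverge along the most natural sequence.

\begin{exam}
There are finite $2$-groups $H_2,H_3,\ldots$ and three commuting actions of the FC group $H=\bigoplus_{n\geq2}H_n$ for which the integrals of the averages \eqref{eq:separate} diverge along the subgroups $F_N=H_2\times\cdots\times H_N$.
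\end{exam}

\begin{proof}
Let $H_n\leq G_2$ be generated by $(e_s,v_s)$, $s\leq n$. It is finite, and its image in $V_2$ has order $2^n$. Let $\beta:V_2\to\F_2$ vanish only at the identity. For $x\in H^3$ with components $x^{(n)}\in H_n^3$, put
$$
\omega_i(x)=\sum_{n\geq2}\beta\bigl(\Phi_i(x^{(n)})\bigr).
$$
The sum has finitely many nonzero terms, because $\Phi_i(e,e,e)\in\{0,1\}$ and $\beta(1)=0$. By Proposition~\ref{prop:identity}, these functions solve \eqref{eq:triple} on $H$, with $c(g)=\sum_n\beta(\bar g_n)$ for $g=(g_n)_{n\geq2}$. Lemma~\ref{lem:realization} gives three commuting actions with correlation $(-1)^{c(g)}$. Its averages are
$$
\frac1{|F_N|}\sum_{g\in F_N}(-1)^{c(g)}
=(-1)^{N-1}\prod_{n=2}^N(1-2^{1-n}).
$$
The product tends to a positive limit, while the sign alternates.
\end{proof}

\end{document}
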